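\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pf}{\medskip\noindent Proof.\ }
\begin{document}

\title{K\"ahler-Einstein Metrics for all quasi smooth Weighted Complete Intersections of small Index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Every anticanonically embedded quasi smooth log del Pezzo surface in a weighted projective 3-space has a K\"ahler-Einstein metric. This was established family by family, starting from the criterion of Demailly and Koll\'ar [DK], in the papers [JK1], [BGN], [Ar] and [CPS]. The same is now known for terminal quasi smooth threefold weighted complete intersections of index 1, again by going through a list. The last cases are due to Campo and Okada [CO] and to Morita [Mo].

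In higher dimension no lists are available, and the known results restrict the weights. For weighted hypersurfaces, Johnson and Koll\'ar [JK2] need the two smallest weights to be large, and Sano and Tasin [ST] need a large weight dividing the degree. Further families are treated in [CFST]. When all weights are 1, Zhuang [Zh] settled smooth complete intersections of index 1, codimension $c$ and dimension $n\ge 10c$, and Abban and Zhuang [AZ] settled smooth hypersurfaces of index $I\ge 3$ and dimension $n\ge I^3$. See also [CDG] for general members and [LX] for quartics.

Here we remove all conditions on the shape of the weights, the degrees and the equations, in every codimension. Let $X$ be any quasi smooth Fano weighted complete intersection of codimension $c$, dimension $n\ge 2c$ and index $I$, and let $a$ be the smallest weight. The Lichnerowicz obstruction [GMSY] says that a K\"ahler-Einstein metric can exist only if $I\le (n+1)a$. We prove that it does exist if
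$$I\ \le\ \frac{(n+1)a}{200c^4}.$$
So in each codimension, and for each index, all quasi smooth Fano weighted complete intersections of large dimension are K\"ahler-Einstein, and their links are Sasaki-Einstein. This follows from a lower bound for the stability threshold which holds for all $I<(n+1-2c)a$. We show that no such bound exists for $I=(n+1-c)a$. See Theorem 4.1.

The proof starts from the optimal degeneration of $X$ given by [LXZ] and [BLZ], and tries to extend it to a degeneration of the ambient space. The obstructions are poles of certain vector fields. The Brian\c con-Skoda theorem shows that all coordinates of small valuation vanish along these poles, and optimality shows that such coordinates have very large weight. Quasi smoothness then limits their number.

\section{Quasi smooth Fano Complete Intersections in weighted Projective Spaces}

Let $S=\C[x_1,\dots,x_M]$, where $x_j$ has positive integer weight $a_j$ and $\gcd(a_1,\dots,a_M)=1$. Write $a=\min a_j$ and $a_{\max}=\max a_j$. Let $f_1,\dots,f_c$, with $c\ge1$, be homogeneous of degrees $d_1\le\dots\le d_c=d$. We assume that they have no linear terms, since a variable that occurs linearly can be eliminated. Put
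$$R=S/(f_1,\dots,f_c),\qquad Y=\operatorname{Spec}R,\qquad f_{ij}=\partial f_i/\partial x_j .$$
We assume that $X=\operatorname{Proj}R\subset\PP(a_1,\dots,a_M)$ is \emph{quasi smooth}, that is, $(f_{ij})$ has rank $c$ on $Y\setminus\{0\}$. We write $n=\dim X\ge2$ and $m=n+1=M-c$.

The quotient $X=(Y\setminus\{0\})/\C^*$ is an orbifold. Let $\Delta$ be its branch divisor, which is zero if $X$ is well formed. Then $-(K_X+\Delta)\sim_\Q\cO_X(I)$, where $I=\sum a_j-\sum d_i$ is the \emph{index}. We always assume $I>0$.

\paragraph{Conditions 2.1}{\it Quasi smoothness has the following consequences.

(I) At each $P\in Y\setminus\{0\}$ some minor $J=\det(f_{ij})_{j\in U}$ is nonzero. We can order $U=\{j_1,\dots,j_c\}$ so that $f_i$ contains $x_{j_i}$ times a nonconstant monomial in the variables not vanishing at $P$. Call the variables in $U$ \emph{eliminated} and the other $m$ variables \emph{free}. Then
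\begin{equation}\label{index}
I=\sum_{j\ \mathrm{free}}a_j-\sum_i(d_i-a_{j_i}).
\end{equation}

(II) If $a_j>d/2$, then the coordinate point $P_j$ lies on $Y$, and the $c$ variables eliminated at $P_j$ have weights $d_i-a_j$. In particular $a_j<d_1$.} $\Box$\medskip

The form $\Omega=J^{-1}\bigwedge_{j\ \mathrm{free}}dx_j$ is independent of $U$ up to sign, and generates the canonical module of $R$.

\paragraph{Lemma 2.2}{\it Let $\omega$ be a real valuation on $S$, trivial on $\C$, which is $\ge\lambda>0$ on every $f_i$ and on every $c\times c$ minor of $(f_{ij})$. Then $\omega(x_j)\ge a_j\lambda/(cd)$ for all $j$.}

\pf Let $\mu=\omega(x_j)/a_j$ be minimal. The $f_i$ and the minors have degree $\le cd$, and their only common zero is the origin. Write a power $x_j^k$ as a homogeneous combination of them. For one of them, say $g$, we get $ka_j\mu\ge\lambda+(ka_j-\deg g)\mu$. Thus $\mu\deg g\ge\lambda$. $\Box$\medskip

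In the next two lemmas we assume
\begin{equation}\label{small}
0<I<(m-2c)a .
\end{equation}
We fix $P\in Y\setminus\{0\}$ and a set $H$ of variables containing all those that do not vanish at $P$. Given a choice of $U$ at $P$, we write
\begin{align*}
s&=\text{the smallest weight of an eliminated variable},\\
\sigma&=\text{the sum of the weights of the free variables not in }H.
\end{align*}
Throughout, $\epsilon=1/(10c)$.

\paragraph{Lemma 2.3}{\it Assume that $a_{\max}>(1-\epsilon)d$ and that all variables in $H$ have weight $\ge d_1/2$. Then $s\sigma\ge\epsilon da$.}

\pf By (2.1.II), $d_1>a_{\max}>(1-\epsilon)d$, so $cd\le(c+\frac19)d_1$. If $\sigma=0$, then (\ref{index}) and $d_1\ge2a$ give
$$I\ \ge\ md_1/2-cd+ca\ \ge\ (m-2c-\tfrac29)a+ca,$$
contradicting (\ref{small}). Hence $\sigma\ge a$, and it suffices to rule out that both $s<\epsilon d$ and $\sigma<\epsilon d$. Assume both. Then every variable of weight $\ge\epsilon d$ is eliminated or lies in $H$.

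Suppose $d/2<a_j\le d_1-\epsilon d$. The $c$ variables of weights $d_i-a_j\ge\epsilon d$ given by (2.1.II) cannot all be eliminated at $P$, because $s<\epsilon d$. So one of them lies in $H$, and $a_j\le d-d_1/2<(1+\epsilon)d/2$. Hence a variable in $H$ has weight either $>(1-2\epsilon)d$ or within $\epsilon d/2$ of $d/2$. Applying (2.1.I) to the eliminated variables, we see that every variable is of one of three kinds:
\begin{align*}
\text{small:}&\quad a_j<2\epsilon d, &&\chi_j=0;\\
\text{middle:}&\quad (1-3\epsilon)d/2<a_j<(1+\epsilon)d/2, &&\chi_j=1/2;\\
\text{large:}&\quad (1-2\epsilon)d<a_j<d, &&\chi_j=1.
\end{align*}
No small variable lies in $H$. Put $h=\sum\chi_j$.

If $h\le c-\frac12$, then
$$c(1-\epsilon)d\ <\ \sum a_j\ \le\ \sigma+2c\epsilon d+(c-\tfrac12)(1+\epsilon)d .$$
So $\sigma>(\frac12-4c\epsilon)d\ge\epsilon d$, a contradiction.

If $h\ge c$, let $N=a_k/\chi_k$ be the least of the numbers $a_j/\chi_j$ with $\chi_j\ne0$. Then $2a\le N\le a_{\max}<d_1$. In a monomial of degree $\le d$ the numbers $\chi_j$ add up to at most 1. So no $f_i$ contains a power of $x_k$, and $P_k\in Y$. Put $a_j'=a_j-N\chi_j\ge0$. Since $a_k'=0$, the variables eliminated at $P_k$ satisfy $a'_{j_i}\ge d_i-N$. At least $m-2h$ of the variables free at $P_k$ are small. Therefore
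$$I=\sum a_j'+Nh-\sum d_i\ \ge\ (m-2h)a+N(h-c)\ \ge\ (m-2c)a,$$
contradicting (\ref{small}). $\Box$

\paragraph{Lemma 2.4}{\it Assume that one of the following holds:

\noindent (1) All variables in $H$ have weight $>d/2$.

\noindent (2) All variables in $H$ have weight $\ge d/2$, with equality for those not vanishing at $P$.

Then $U$ can be chosen at $P$ so that $s\sigma\ge da/4$.}

\pf Let $N$ be the largest weight of a variable not vanishing at $P$. We first choose $U$ so that $d_i-a_{j_i}=N$ for all $i$. In case (2) any $U$ will do. In case (1) the coordinate subspace $\Lambda$ spanned by $H$ lies in $Y$, and the $f_{ij}$ restrict to linear forms on $\Lambda$. Let $P'$ be obtained from $P$ by setting the coordinates of weight $<N$ to zero, and choose $U$ at $P'$. Then $d_i-a_{j_i}=N$. The minor $J|_\Lambda$ has ordinary degree $c$ and weighted degree $cN$, so $J(P)=J(P')\ne0$.

Let $l$ be the number of free variables in $H$. Suppose $l\ge c$. In case (2), formula (\ref{index}) gives $I\ge(m-l)a+(l-c)N\ge(m-c)a$. In case (1), apply (\ref{index}) at the coordinate point of the lightest variable of $H$, of weight $N'$. All of $H$ is free there, so $I\ge(m-|H|)a+(|H|-c)N'\ge(m-c)a$. Both contradict (\ref{small}).

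So $l\le c-1$, and $\sigma\ge(m-c+1)a\ge ca$. By (2.1.II), the weights in $H$ are at most $d_1=N+s$. Now (\ref{index}) gives $\sigma\ge cN-(c-1)(N+s)\ge N-cs$. Hence
$d\le 2N\le 2\sigma+2cs\le 4s\sigma/a$. $\Box$

\section{Optimal Degenerations and the Existence of K\"ahler-Einstein Metrics}

From now on a \emph{valuation} $u$ of a function field $K$ over $\C$ is a nonnegative rational multiple of the order of vanishing along a prime divisor on some model of $K$.

The forms $dg/g$, with $g\in K^*$, span a lattice in $\Omega_K^1$ over the valuation ring. We use it to define the order $u(\cdot)$ of differential forms, derivations and their exterior products. For a derivation, $u(\partial)=\min_g\big(u(\partial g)-u(g)\big)$. Contraction with a form of top degree adds orders. If $\Omega$ generates the canonical sheaf at the center of $u$, then $u(\Omega)$ is the log discrepancy of $u$. A form defined over a subfield has the same order whether computed in the subfield or in $K$, because in characteristic zero the smaller lattice is saturated in the larger one.

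\paragraph{Definition} Let $B$ be a finitely generated graded domain with $B_0=\C$ and Hilbert series $h_B(z)$. A valuation $u$ is \emph{graded} if $u(\sum g_k)=\min u(g_k)$ for $g_k\in B_k$. Let $p_k$ be the largest sum of the values of $u$ on a basis of $B_k$, and put
$$p_u(z)=\sum_kp_kz^k,\qquad \theta(u)=\lim_{z\to1^-}(1-z)\,\frac{p_u(z)}{h_B(z)} .$$
The limit exists. It is $\dim B$ times the expected vanishing order $\lim p_k/(k\dim B_k)$ of [FO] and [BJ].

\paragraph{Lemma 3.1}{\it Let $u,u_1,u_2$ be graded valuations on $B$.

\noindent (1) If $u\ge u_1+u_2$ on homogeneous elements, then $\theta(u)\ge\theta(u_1)+\theta(u_2)$.

\noindent (2) If $0\ne g\in B_e$ with $e>0$, then $\theta(u)=u(g)/e+\theta'$, where $\theta'$ is the same limit for the quotient filtration on $B/(g)$. If $u\ge0$ on $B$, then $\theta'\ge0$. If moreover some homogeneous $y$ with $u(y)>0$ is not nilpotent modulo $g$, then $\theta'>0$.

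\noindent (3) If $\partial$ is a derivation of $B$ of degree $-e<0$ and $\deg_\partial g=\max\{k:\partial^kg\ne0\}$, then $\theta(-\deg_\partial)\ge-1/e$.

\noindent (4) If $B=B'[x]$ is a polynomial ring over $B'$, with $\deg x=e$, and $u(\partial/\partial x)\ge-b$, then $\theta(u)\le\theta(u|_{B'})+b/e$.

\noindent (5) If $B=\C[x_1,\dots,x_m]$ has all weights $\ge a$, and $u\ge0$ on $B$, then $\theta(u)\le u(dx_1\wedge\dots\wedge dx_m)/a$.}

\pf (1) Two filtrations of a finite dimensional space have a common adapted basis.

(2) The sequence $0\to gB\to B\to B/(g)\to0$ gives
$$(1-z^e)p_u=z^eu(g)h_B+p',\qquad h_{B/(g)}=(1-z^e)h_B,$$
where $p'$ is the series of the quotient filtration. This proves the formula. For the last claim, choose a minimal prime $\mathfrak p$ of $(g)$ not containing $y$. The filtration is $\ge ku(y)$ on the multiples of $y^k$. So $p'\ge u(y)\,h_{B/\mathfrak p}\sum_{k\ge1}z^{k\deg y}$, and $\dim B/\mathfrak p=\dim B/(g)$.

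(3) Let $h_k$ be the Hilbert series of $\ker\partial^{k+1}/\ker\partial^k$. Since $\partial$ injects each of these quotients into the previous one, $h_k\le z^eh_{k-1}$ for $0<z<1$. Hence $(1-z^e)\sum kh_k\le z^eh_B$.

(4) Filter $B$ by the degree in $x$. If $g$ has degree $k$ in $x$, its leading coefficient $\partial_x^kg/k!$ has value $\ge u(g)-kb$. So $p_u\le\sum_kz^{ke}(p_{u|B'}+kb\,h_{B'})$.

(5) Let $-b_j$ be the order of $\partial/\partial x_j$ on $\C(x_1,\dots,x_j)$. Then $b_j\ge u(x_j)\ge0$, and $b_j=u(dx_1\wedge\dots\wedge dx_j)-u(dx_1\wedge\dots\wedge dx_{j-1})$. Apply (4) $m$ times. $\Box$\medskip

Up to scaling, prime divisors over $X$ correspond to nontrivial graded valuations $v\ge0$ on $R$ whose center in $Y$ is not the origin. The log discrepancy for $(X,\Delta)$ is $v(\Omega)$. So the \emph{stability threshold} of [FO], [BJ] is
\begin{equation}\label{rho}
\delta(X,\Delta)=\frac{m\rho}{I},\qquad\text{where}\quad\rho=\inf_v\frac{v(\Omega)}{\theta(v)} .
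\end{equation}

\paragraph{Theorem 3.2}([LXZ], Theorems 1.2 and 1.6; [BLZ]) {\it

\noindent (1) If $\delta(X,\Delta)>1$, then $(X,\Delta)$ is K-stable and has a K\"ahler-Einstein metric.

\noindent (2) If $\delta(X,\Delta)\le1$, then the threshold is computed by a divisor which induces a special test configuration, with central fiber $(X_0,\Delta_0)$ satisfying $\delta(X_0,\Delta_0)=\delta(X,\Delta)$.} $\Box$\medskip

The metric in (1) is smooth in the orbifold sense [LT]. It gives a Sasaki-Einstein metric on the link of $Y$, see [BGK].

\emph{For the rest of this section assume $\delta(X,\Delta)\le1$.} Let $v$ be given by (3.2.2), let $C\subset Y$ be its center, and put
$$A=v(\Omega)=\rho\,\theta(v)>0,\qquad\bar R=\gr_vR .$$
The cone over a special test configuration is a special degeneration of the cone (see [LWX]). So $\bar R$ is a finitely generated normal Cohen-Macaulay domain, the coordinate ring of the cone over $(X_0,\Delta_0)$. It is bigraded, by degree and by the value of $v$, which we call the \emph{level}. Its part of level 0 is $\C[C]$. The form $\Omega$ specializes to a generator $\Omega_0$ of the canonical module of $\bar R$, of degree $I$ and level $A$. We use optimality in the following form.

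\paragraph{Lemma 3.3}{\it If $u$ is a bigraded valuation on $\bar R$ with $u\ge0$ on $\C[C]$, then $u(\Omega_0)\ge\rho\,\theta(u)$.}

\pf Adding $\lambda$ times the level to $u$ adds $\lambda A$ to both sides. By finite generation we may therefore assume $u\ge0$ on $\bar R$. Let $\mu\ge0$ be the minimum of $u(g)/\deg g$. Then $u-\mu\deg$ is trivial or comes from a divisor over $X_0$. By (3.2.2), $u(\Omega_0)-\mu I\ge\rho(\theta(u)-\mu m)$. Finally $I\ge m\rho$ by (\ref{rho}). $\Box$

\subsection{Lifting the Degeneration}

Choose $U$ at a general point of $C$, so that $v(J)=0$. The $f_i$ and the free variables are \'etale coordinates on $(J\ne0)\subset\C^M$. Let $\eta_i$ and $\xi_j$ be the dual derivations of $S[1/J]$, and put $\xi_j=0$ for $j\in U$. They commute, and
\begin{equation}\label{chain}
\partial/\partial x_j=\xi_j+\sum_if_{ij}\,\eta_i .
\end{equation}
Each $\xi_j$ is tangent to $Y$. Its contraction with $\Omega$ is regular at the generic point of $C$, so $v(\xi_j)\ge-A$.

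For $t=(t_1,\dots,t_c)\in\Q^c$ with all $t_i\ge A$, define a graded valuation on $S$ by
$$w_t(g)=\min_{\alpha\in\mathbb N^c}\big(v(\eta^\alpha g|_Y)+\langle\alpha,t\rangle\big).$$
It is $\ge0$ on $S$, and $w_t(\xi_j)\ge-A$, $w_t(\eta_i)\ge-t_i$. By (\ref{chain}),
\begin{equation}\label{shift}
w_t(\partial/\partial x_j)\ \ge\ -\max_it_i\quad\text{for all } j .
\end{equation}
We denote initial forms by a bar, and put $B_t=\gr_{w_t}S$ and $W=\bar R[1/\bar J]$. Taylor expansion in the $f_i$ gives
$$B_t\ \subset\ B_t[1/\bar J]\ =\ W[\bar f_1,\dots,\bar f_c].$$
Here $W$ is contained in $B_t[1/\bar J]$ because, for large $k$, the initial form of $\sum_{|\alpha|\le k}(-f)^\alpha\eta^\alpha g/\alpha!$ is that of $g|_Y$. We write $\bar\eta_i=\partial/\partial\bar f_i$. Setting all $\bar f_i=0$ maps $B_t$ into $\bar R$.

\paragraph{Definition} We call $t$ \emph{admissible} if $B_t\to\bar R$ is onto. Equivalently, there are homogeneous $g_1,\dots,g_r\in S$ with $w_t(g_k)=v(g_k|_Y)$ such that the initial forms of the $g_k|_Y$ generate $\bar R$.\medskip

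Any $t$ with large entries is admissible, and increasing $t$ preserves admissibility.

\paragraph{Lemma 3.4}{\it Let $t$ be admissible.

\noindent (1) $B_t$ is free over $\C[\bar f_1,\dots,\bar f_c]$, with $B_t/(\bar f_1,\dots,\bar f_c)=\bar R$. It is normal and generated by the $\bar g_k$ and the $\bar f_i$. Its canonical module is generated by $\Omega_0\wedge d\bar f_1\wedge\dots\wedge d\bar f_c$.

\noindent (2) Let $\emptyset\ne E\subset\{1,\dots,c\}$, and decrease all the $t_i$ with $i\in E$ by the same amount, keeping them $\ge A$. There is a last admissible vector $t'$ on this segment. Either $t'_i=A$ for some $i\in E$, or some $\bar\eta_i$ with $i\in E$ has a pole along a prime divisor of $\operatorname{Spec}B_{t'}$.}

\pf (1) Lifts to $B_t$ of a bihomogeneous basis of $\bar R$ are independent over $\C[\bar f]$, as one sees from the terms of lowest order in $\bar f$. They span a module with Hilbert series $h_R/\prod(1-z^{d_i})=h_S=h_{B_t}$, so they span $B_t$. Thus $\bar R$ is the quotient of $B_t$ by a homogeneous regular sequence. It follows that $B_t$ is generated as stated, and is normal and Gorenstein. Take a generator of its canonical module with residue $\Omega_0$. It equals $\Omega_0\wedge d\bar f_1\wedge\dots\wedge d\bar f_c$ times a unit of $W[\bar f]$. This unit does not involve $\bar f$, so it is 1.

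(2) The definition of $w_t$ makes sense for real $t$. Fix a generator of $\bar R$, of degree $e$ and level $\lambda$. Its lifts $g\in S_e$ with $w_t(g)\ge\lambda$ form an affine subspace, which shrinks as $t$ decreases. A nested family of nonempty affine subspaces of $S_e$ has a common point, so admissibility is a closed condition on the segment. For fixed $g_k$ it is given by finitely many rational linear inequalities in $t$, so the last admissible vector $t'$ is rational.

Suppose that no $\bar\eta_i$ with $i\in E$ has a pole. By normality these derivations preserve $B_{t'}$. By Taylor's formula, so does the substitution $\bar f_i\mapsto0$ for $i\in E$. Hence we can choose the $g_k$ so that the $\bar g_k$ do not involve these $\bar f_i$. Then $w_{t'}(g_k)$ is unchanged when the $t_i'$ with $i\in E$ are slightly decreased. So some $t_i'$ with $i\in E$ equals $A$. $\Box$

\paragraph{Estimate 3.5}{\it Let $t$ be admissible and $T=\max t_i$. Take any choice of eliminated variables at a general point of $C$, not necessarily the one used to define $w_t$, and let $s$ be their smallest weight. Then
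$$\theta(v)\ \le\ \theta(w_t)\ \le\ \frac Aa+\frac{cT}{s},\qquad\qquad A\ \ge\sum_{j\ \mathrm{free}}v(x_j).$$}

\pf By (3.4.1), $\theta(w_t)=\theta(v)+\sum t_i/d_i$. Let $S'$ be the polynomial ring in the free variables. It embeds in $R$, and $w_t\le v$ on it. By (\ref{shift}) and (3.1.4), $\theta(w_t)\le\theta(v|_{S'})+cT/s$. Moreover $v(\bigwedge_{\mathrm{free}}dx_j)=A$. This gives the last inequality, and by (3.1.5) it gives $\theta(v|_{S'})\le A/a$. $\Box$

\subsection{The Polar Divisors}

It remains to bound $T$, and by (3.4.2) we must understand the poles of the $\bar\eta_i$. In this subsection $t$ is admissible, $B=B_t$, and $i$ is an index such that
$$t_i=\min_lt_l>A\quad\text{and}\quad\bar\eta_i\text{ has a pole on }\operatorname{Spec}B .$$
Note that $\bar J$ vanishes on every polar divisor. Put
$$\mu=\frac{t_i-A}{2cd},$$
and call a variable $x_j$ \emph{slow} if $v(x_j)<a_j\mu$. Every variable not vanishing on $C$ is slow. If $x_j$ is slow, then $v(x_j)<t_i$, so $\bar x_j$ lies in $W$ and has level $v(x_j)$.

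\paragraph{Proposition 3.6}{\it

\noindent (1) If $x_j$ is slow, then $\bar x_j$ vanishes on every polar divisor of $\bar\eta_i$.

\noindent (2) If $t=(T,\dots,T)$, and $(T,\dots,T,T')$ is admissible for some $T'<T$, then $T'\ge(d-a_{\max})\mu$.}

\pf The statements are unchanged when $v$, $t$ and $T'$ are multiplied by the same constant. So we may assume that they are integral and that $N=t_i-A$ is a large integer. It is enough to prove them with $\mu$ replaced by $\mu_N=(N-1)/(2cd)$, and then let the constant grow.

Let $\cB=\bigoplus_{\lambda\in\mathbb Z}\{g\in S:w_t(g)\ge\lambda\}\,\tau^{-\lambda}$. Then $\cB/(\tau)=B$, and $\cB$ is generated over $\C[\tau]$ by the elements $G_k=\tau^{-v(g_k)}g_k$ and $F_l=\tau^{-t_l}f_l$. Let $D$ be a polar divisor of $\bar\eta_i$, and let $\cO$ be the local ring of $\cB$ at the generic point of $D$. Since $\cO/(\tau)$ is a discrete valuation ring, $\cO$ is regular of dimension 2 and essentially smooth over $\C[\tau]$. The elements $\tau,J$ form a system of parameters.

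Put $T=\max t_l$. The derivations $\tau^{t_l}\eta_l$ and $\tau^A\xi_j$ preserve $\cB[1/J]$, and $\tau^T\partial/\partial x_j$ preserves $\cB$ by (\ref{shift}). Choose $g\in\cB$ such that $\bar\eta_i(g\bmod\tau)$ has a pole along $D$. Let $\ell_l$ be the class of $\tau^T\eta_l(g)$ in the $\cO$-module
$$\cO[1/J]\ \big/\ \big(\cO+\tau^{T-A}\cO[1/J]\big).$$
By (\ref{chain}), $\sum_lf_{lj}\ell_l=0$ for all $j$. So $\ell_i$ is killed by all $c\times c$ minors of $(f_{lj})$. It is also killed by $\tau^N$. But $\tau^{N-1}\ell_i\ne0$. Otherwise, since $\tau$ is prime and does not divide $J$, we would get $\tau^{t_i}\eta_i(g)\in\cO+\tau\cO[1/J]$, against the choice of $g$.

Let $\mathfrak j\subset\cO$ be generated by the minors and $\tau^N$. It is primary to the maximal ideal, and $\tau^{N-1}\notin\mathfrak j$. The Brian\c con-Skoda theorem [LS] says that in a regular local ring of dimension 2 the integral closure of $\mathfrak j^2$ lies in $\mathfrak j$. So $\tau^{N-1}$ is not integral over $\mathfrak j^2$, and there is a valuation $\omega$ dominating $\cO$ with
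$$\omega(\tau)=1,\qquad\omega(\mathfrak j)>(N-1)/2 .$$
Also $\omega(f_l)\ge t_l>N$. By Lemma 2.2, $\omega(x_j)\ge a_j\mu_N$ for all $j$.

(1) If $\bar x_j$ does not vanish on $D$, then $\tau^{-w_t(x_j)}x_j$ is a unit of $\cO$. Hence $v(x_j)\ge w_t(x_j)=\omega(x_j)\ge a_j\mu_N$.

(2) Choose the $g_k$ for the admissible vector $(T,\dots,T,T')$. They also serve for $t$. Then $w_t(\eta_cg_k)\ge v(g_k)-T'$, so $\tau^T\eta_c(G_k)\in\tau^{T-T'}\cB[1/J]$. Hence $\tau^T\eta_c$ induces a derivation of $\cB/(\tau^{T-T'})$ which kills the $G_k$ and $F_1,\dots,F_{c-1}$, and sends $F_c$ to 1. By smoothness it lifts to a $\C[\tau]$-derivation $\nu$ of $\cO$.

By admissibility of $(T,\dots,T,T')$, each $x_j$ is a polynomial in $\tau$, the $G_k$, $F_1,\dots,F_{c-1}$ and $\tau^{T-T'}F_c$. So $\nu(x_j)\in\tau^{T-T'}\cO$. Now
$$\tau^T\nu(F_c)=\nu(f_c)=\sum_jf_{cj}\,\nu(x_j),$$
and $\nu(F_c)$ is a unit. Applying $\omega$ gives $T\ge(d-a_{\max})\mu_N+T-T'$. $\Box$\medskip

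Next we test the optimality of the degeneration against a valuation built from a polar divisor.

\paragraph{Proposition 3.7}{\it Assume that $\rho\,\theta(w_t)\le t_i/2$. Then every slow variable has weight $\ge d_i/2$. If one of them has weight exactly $d_i/2$ and $i=c$, then all variables not vanishing on $C$ have weight $d/2$.}

\pf Let $D$ be a polar divisor of $\bar\eta_i$ and $u=\ord_D$. As a component of $(\bar J=0)$, $D$ is bihomogeneous. Let $u_0$ be the restriction of $u$ to the fraction field of $W$, which is that of $\bar R$. Let $\tilde u$ be the Gauss extension of $u_0$ to $W[\bar f]$, given by the least value of a coefficient. Since $u(\bar f_l)\ge0$, Taylor's formula gives
\begin{equation}\label{gauss}
\tilde u(g)=\min_\alpha u(\bar\eta^\alpha g).
\end{equation}

We compute $\theta(\tilde u)$ on $B$ and $\theta(u_0)$ on $\bar R$. By (3.4.1), $B/(\bar f_1,\dots,\bar f_l)$ embeds in $W[\bar f_{l+1},\dots,\bar f_c]$. Setting a variable to zero can only increase the Gauss valuation, and $\tilde u(\bar f_l)=0$. So $c$ applications of (3.1.2) give $\theta(u_0)\ge\theta(\tilde u)$. The level 0 part of $B$ is $\C[C]\subset W$, so $u_0\ge0$ on $\C[C]$, and Lemma 3.3 applies.

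Put $\pi=-u(\bar\eta_1\wedge\dots\wedge\bar\eta_c)$. Contracting with the regular forms $d\bar f_l$ shows that $u(\bar\eta_l)\ge-\pi$ for all $l$. The $\bar\eta_l$ kill $\bar J$, so their regular multiples are tangent to $D$, and $u(\bar\eta_l)$ is the usual order along $D$. In particular $\pi\ge1$. By (3.4.1), $\Omega_0$ is the contraction of $\bar\eta_1\wedge\dots\wedge\bar\eta_c$ with a generator of the canonical module of $B$, which has order 1. Hence
\begin{equation}\label{test}
1-\pi\ =\ u_0(\Omega_0)\ \ge\ \rho\,\theta(\tilde u).
\end{equation}

\emph{Step 1: $\pi=1$.} By (\ref{gauss}), $\tilde u\ge u-\pi\deg_{\bar f}$, where $\deg_{\bar f}$ is the total degree in the $\bar f_l$. Levels in $W$ are nonnegative, so an element of $B$ of level $\lambda$ has $\deg_{\bar f}\le\lambda/t_i$. Since $\theta(u)>0$ by (3.1.2), we get from (3.1.1)
$$\rho\,\theta(\tilde u)\ >\ -\pi\rho\,\theta(w_t)/t_i\ \ge\ -\pi/2 .$$
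Then (\ref{test}) gives $\pi<2$. So $\pi=1$, $u_0(\Omega_0)=0$ and $\theta(\tilde u)\le0$. Since $D$ was arbitrary, all poles of $\bar\eta_i$ are simple.

\emph{Step 2: $\tilde u(g)=\min_ku(\bar\eta_i^kg)$.} The form $\Omega_0\wedge\bigwedge_{l\ne i}d\bar f_l$ has order $1+u(\bar\eta_i)=0$. It follows that the residues of the $\bar f_l$ with $l\ne i$ are algebraically independent over the residue field of $u_0$. Indeed, lift a relation of least degree to a polynomial $Q$. Then $d(Q(\bar f))$ has positive order. Wedging it with $\Omega_0$ and with all but one of these $d\bar f_l$ shows that the partial derivatives of $Q$ are relations too, which is absurd.

Now $u'(g)=\min_ku(\bar\eta_i^kg)$ is the valuation obtained by substituting $\bar f_i+\zeta$ for $\bar f_i$ and taking the Gauss extension of $u$ in the new variable $\zeta$. It extends $u_0$, and the residues of all the $\bar f_l$ for $u'$ are algebraically independent over the residue field of $u_0$. So $u'=\tilde u$.

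\emph{Step 3.} Let $x_j$ be slow. We may assume $a_j<d_i$. By Step 1 and (3.6.1), $\partial=\bar x_j\bar\eta_i$ is a derivation of $B$, of degree $a_j-d_i$. Since $\bar x_j\in W$, $\deg_\partial$ is the degree in $\bar f_i$. By Step 2, $\tilde u\ge u-\deg_\partial$. So Lemma 3.1 gives
$$0\ \ge\ \theta(\tilde u)\ \ge\ \theta(u)-\frac1{d_i-a_j}\ \ge\ \frac1{a_j}-\frac1{d_i-a_j},$$
and $a_j\ge d_i/2$.

Suppose that $i=c$ and $a_j=d/2$. Then $\theta(u)=1/a_j$. The variables not vanishing on $C$ are slow, so their initial forms vanish on $D$. By (3.1.2) they are nilpotent modulo $\bar x_j$. They have level 0, so $\bar x_j$ has level 0 and vanishes on $C$ only at the origin. Thus $C$ is a curve. The ring $\C[C]$ is normal, being the level 0 part of $B$, so it is a polynomial ring generated by one of the slow variables. That variable has weight $\ge d/2$, and all weights are $<d$. So every variable not vanishing on $C$ has the same weight as $x_j$. $\Box$

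\section{Complete Intersections of small Index}

\paragraph{Theorem 4.1}{\it Let $X$ be a quasi smooth weighted complete intersection as in Section 2, of dimension $n$, codimension $c$ and index $I>0$, and let $a$ be the smallest weight.

\noindent (1) If $I<(n+1-2c)a$, then
$$\delta(X,\Delta)\ >\ \min\Big\{1,\ \frac{(n+1)a}{200\,c^4\,I}\Big\}.$$

\noindent (2) If $n\ge2c$ and $I\le(n+1)a/(200c^4)$, then $(X,\Delta)$ is K-stable and has an orbifold K\"ahler-Einstein metric, and the link of $Y$ has a Sasaki-Einstein metric.

\noindent (3) For all $c\ge1$ and $n\ge\max\{2,2c-2\}$ there are such $X$ with $a=1$, $I=n+1-c$ and $\delta(X,\Delta)$ arbitrarily small.}

\paragraph{Remarks}

\noindent (i) By (4.1.2), every anticanonically embedded quasi smooth weighted complete intersection with $n+1\ge200c^4$ is K\"ahler-Einstein.

\noindent (ii) The range of $I$ in (4.1.2) is within the factor $200c^4$ of the Lichnerowicz bound. By (4.1.3), the range in (4.1.1) cannot be enlarged to reach $(n+1-c)a$.

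\noindent (iii) For $n=c=2$ the examples in (4.1.3) have index 1 and are not well formed. So for orbifolds some hypothesis on the dimension is needed even in index 1.

\noindent (iv) I do not expect $200c^4$ to be near the best constant. The theorem leaves open the well formed case of index 1 when $n$ is small compared with $c^4$. It also does not settle the conjecture that all smooth Fano complete intersections in $\PP^N$ are K\"ahler-Einstein [CDG].

\pf (1) Suppose not. By (\ref{rho}), $\delta(X,\Delta)\le1$ and $\rho\le a/(200c^4)$. Take $v$, $A$ and $C$ as in Section 3, and let $P$ be a general point of $C$. We show that
\begin{equation}\label{goal}
\theta(v)\ \le\ 190\,c^4A/a,
\end{equation}
which contradicts $A=\rho\,\theta(v)$.

Let $T\ge A$ be the least number such that $t=(T,\dots,T)$ is admissible. If $T=A$, then Estimate 3.5 gives (\ref{goal}). Otherwise, by (3.4.2), some $\bar\eta_i$ has a pole on $\operatorname{Spec}B_t$. Put $\mu=(T-A)/(2cd)$. We have 2 cases.\medskip

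\emph{Case 1: $a_{\max}>(1-\epsilon)d$.} Let $H$ be the set of slow variables. By Estimate 3.5, $\rho\,\theta(w_t)\le\rho(c+1)T/a\le T/2$. So by Proposition 3.7 the weights in $H$ are $\ge d_1/2$, and Lemma 2.3 gives $s\sigma\ge da/(10c)$. By Estimate 3.5, $A\ge\mu\sigma$. Hence
$$\frac Ts\ =\ \frac{A+2cd\mu}{s}\ \le\ \frac Aa+\frac{2cdA}{s\sigma}\ \le\ (1+20c^2)\frac Aa .$$
Estimate 3.5 now gives $\theta(v)\le(1+c+20c^3)A/a$, which implies (\ref{goal}).\medskip

\emph{Case 2: $a_{\max}\le(1-\epsilon)d$.} Let $T'\ge A$ be the least number such that $t'=(T,\dots,T,T')$ is admissible. If $T'<T$, then (3.6.2) gives $T'\ge\epsilon d\mu=(T-A)/(20c^2)$. So in any case
$$T\ \le\ 21c^2\,T' .$$
If $T'=A$, then (\ref{goal}) follows from Estimate 3.5. Otherwise $\bar\eta_c$ has a pole on $\operatorname{Spec}B_{t'}$, and Section 3.2 applies to $t'$, with $i=c$ and $\mu'=(T'-A)/(2cd)$. Let $H$ be the corresponding set of slow variables. We have
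$$\rho\,\theta(w_{t'})\ \le\ \rho(c+1)T/a\ \le\ 42c^3\rho\,T'/a\ \le\ T'/2 .$$
So by Proposition 3.7, $H$ satisfies one of the hypotheses of Lemma 2.4. Choose the eliminated variables at $P$ so that $s\sigma\ge da/4$. Since $A\ge\mu'\sigma$,
$$\frac{T'}{s}\ \le\ \frac Aa+\frac{2cdA}{s\sigma}\ \le\ (1+8c)\frac Aa\ \le\ \frac{9cA}{a}.$$
By Estimate 3.5, $\theta(v)\le A/a+21c^3T'/s\le190c^4A/a$. This proves (\ref{goal}).\medskip

\noindent (2) Since $m\ge2c+1$, we have $m-2c\ge m/(2c+1)>m/(200c^4)$. So (1) applies and gives $\delta(X,\Delta)>1$. Conclude by (3.2.1).\medskip

\noindent (3) Take $m=n+1$ variables $x_1,\dots,x_m$ of weight 1 and $c$ variables $y_1,\dots,y_c$ of weight $N>c$. Since $m\ge2c-1$, we can put
$$f_i=\sum_{j=1}^cx_{i+j-1}\,y_j+g_i(x_1,\dots,x_m),\qquad i=1,\dots,c,$$
with $g_i$ general of degree $N+1$. The index is $m-c$. Along $\Gamma=(x_1=\dots=x_m=0)$ the Jacobian matrix has rank $c$ whenever $y\ne0$, and outside $\Gamma$ it has rank $c$ on $Y$ by Bertini's theorem. So $X$ is quasi smooth.

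Let $v$ be the order of vanishing along $\Gamma\subset Y$. Then $v(\Omega)=m-c=I$. The determinant $\varphi=\det(x_{i+j-1})$ has degree $c$ and is nonzero in $R$. By Cramer's rule, $y_1\varphi$ equals a form of degree $N+c$ in the $x_j$ on $Y$. So $v(\varphi)\ge N+c$, and $\theta(v)\ge(N+c)/c$ by (3.1.2). By (\ref{rho}), $\delta(X,\Delta)\le mc/(N+c)$, which tends to 0 as $N$ grows. $\Box$

\end{document}
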